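\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Keller--Segel system at the critical mass $4\pi$]
{Boundary curvature and infinite-time blow-up in the Keller--Segel system at the critical mass $4\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

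\begin{abstract}
We study the classical Keller--Segel system, fully parabolic or parabolic--elliptic, in a smooth bounded planar domain at the threshold mass $4\pi$.
All solutions are global, and their boundedness is governed by the boundary curvature at the critical points of the Robin function.
An unbounded solution concentrates, along a sequence of times, at a critical point of nonnegative curvature.
Conversely, each strict local extremum of positive curvature produces infinite-time blow-up.
For nondegenerate domains this gives a necessary and sufficient criterion.
An open set of data blows up on every domain with positively curved boundary, whereas on a suitable annular domain every solution is bounded.
In the parabolic--elliptic case the blow-up is exponential, and we determine the exponent.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\subset\R^2$ be a bounded domain with smooth boundary and outward normal $\nu$, and let $\alpha>0$ and $\tau\ge0$.
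This paper concerns the Keller--Segel system \cite{KS}
\begin{equation}\label{KS}
\begin{cases}
\partial_tu=\Delta u-\dv(u\nabla v),&x\in\Omega,\ t>0,\\
\tau\partial_tv=\Delta v-\alpha v+u,&x\in\Omega,\ t>0,\\
\partial_\nu u=\partial_\nu v=0,&x\in\partial\Omega,\ t>0,\\
u(\cdot,0)=u_0,\quad v(\cdot,0)=v_0,&x\in\Omega.
\end{cases}
\end{equation}
The mass $M:=\int_\Omega u$ is conserved.
We ask whether solutions stay bounded when $M$ equals the threshold value $4\pi$.

\subsection{Subcritical and supercritical mass}
Nagai, Senba and Yoshida \cite{NSY} and Gajewski and Zacharias \cite{GZ} proved global boundedness for $M<4\pi$.
Horstmann and Wang \cite{HW} found unbounded solutions for $M>4\pi$ with $M\notin4\pi\mathbb N$.
Finite-time blow-up at the boundary was obtained by Nagai \cite{Nagai} for $\tau=0$, and by Fuest and Lankeit \cite{FL} for $\tau>0$ in circular sectors.
For a system with indirect signal production, Li and Li \cite{LL} reached every $M>4\pi$ by showing that the energy of concentrating steady states stays bounded below, even at quantized masses.
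The constructions in \cite{HW,LL} start from data of very negative energy, which do not exist when $M=4\pi$.

\subsection{Critical mass}
For the parabolic--elliptic system without decay on $\R^2$, solutions of mass $8\pi$ with finite second moment blow up in infinite time \cite{BCM} at a logarithmic rate \cite{DPDMW,BC}.
Radial solutions of mass $8\pi$ in a disk, with a Dirichlet condition for $v$, grow like $e^{c\sqrt t}$ \cite{KaS}.
Li and Li \cite{LL} showed that, for their system on closed surfaces, boundedness at mass $8\pi$ depends on the metric.
Hosono \cite{Hosono} proved global existence at critical mass for the fully parabolic system on $\R^2$, and pointed out that no such result was known for the Neumann problem.

The closest result to ours is due to Choi and Seo \cite{CS}.
For the parabolic--elliptic J\"ager--Luckhaus system on a disk, they proved that generic solutions of mass $4\pi$ blow up in infinite time.
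Their proof rests on the instability of all steady states.
For other domains, or with chemical decay, they obtain this instability for $M\ge8\pi+\alpha|\Omega|$, and they leave the fully parabolic dynamics open.

Curvature conditions are familiar for the stationary problem.
We refer to \cite{DJLW,ChenLin} for closed surfaces, and to the Neumann compactness criterion of Ahmedou, Hu, Wang and Zhang as used in \cite{CS}.
The role of the Robin function in quantized blow-up is described in \cite{Suzuki}.

\subsection{Main results}
Let $G$ denote both the Neumann Green function of $-\Delta+\alpha$ and the associated operator.
The boundary Robin function and its critical set are
\[
R(q):=\lim_{x\to q}\Bigl(G(x,q)+\frac1\pi\log|x-q|\Bigr),\qquad
\mathcal C:=\{q\in\partial\Omega:R'(q)=0\},
\]
where $R'$ is the tangential derivative.
Let $\kappa$ be the curvature of $\partial\Omega$, positive for a disk.
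The initial data are taken from
\[
\mathcal X:=\Bigl\{(u_0,v_0)\in C(\overline\Omega)\times W^{1,4}(\Omega):u_0,v_0\ge0,\ \int_\Omega u_0=4\pi\Bigr\},
\]
with the extra constraint $v_0=Gu_0$ when $\tau=0$.
We write $\|\cdot\|_p$ for the $L^p$ norm and $\wto$ for weak convergence of measures on $\overline\Omega$.
Unless stated otherwise, $\alpha>0$ and $\tau\ge0$ are arbitrary.
We begin with a preliminary fact.

\begin{proposition}\label{global}
Every solution of \eqref{KS} with data in $\mathcal X$ is global.
\end{proposition}

The first theorem is a necessary condition for blow-up.

\begin{theorem}\label{necessary}
Let $(u_0,v_0)\in\mathcal X$ and suppose that $\sup_{t>0}\|u(t)\|_\infty=\infty$.
Then there are $t_j\to\infty$ and $q\in\partial\Omega$ such that
\[
u(t_j)\wto4\pi\delta_q,\qquad R'(q)=0,\qquad\kappa(q)\ge0.
\]
If $\mathcal C$ is finite and $\kappa\ne0$ on $\mathcal C$, then $u(t)\wto4\pi\delta_q$ as $t\to\infty$.
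\end{theorem}

The second theorem is a converse.

\begin{theorem}\label{sufficient}
{\rm(i)} Let $K\subset\partial\Omega$ be nonempty and compact, with $\kappa>0$ on $K$.
Suppose that $R$ is constant on $K$ and strictly smaller on $N\setminus K$, where $N$ is a compact neighborhood of $K$ in $\partial\Omega$.
Then, for a nonempty open set of data in $\mathcal X$,
\[
\min_{p\in N}\int_\Omega u(x,t)|x-p|\,dx\to0\quad\text{and}\quad\|u(t)\|_\infty\to\infty\quad\text{as }t\to\infty.
\]
If $K=\{q\}$ and $N\cap\mathcal C=\{q\}$, these solutions satisfy $u(t)\wto4\pi\delta_q$.

{\rm(ii)} If $q$ is a strict local minimum point of $R$ and $\kappa(q)>0$, then there are smooth positive data in $\mathcal X$ for which $u(t)\wto4\pi\delta_q$ as $t\to\infty$.
\end{theorem}

Together, the two theorems settle the question for nondegenerate domains.

\begin{corollary}
Suppose that $\mathcal C$ is finite, that $R'$ changes sign at each point of $\mathcal C$, and that $\kappa\ne0$ on $\mathcal C$.
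Then every solution of mass $4\pi$ is either bounded or converges to some $4\pi\delta_q$.
The points $q$ that occur are exactly those of $\mathcal C\cap\{\kappa>0\}$.
In particular, all solutions are bounded if and only if $\kappa<0$ on $\mathcal C$.
\end{corollary}

Both blow-up and boundedness of all solutions do occur.

\begin{theorem}\label{examples}
{\rm(i)} Suppose that $\kappa>0$ on $\partial\Omega$, or that $\Omega$ is simply connected and $\alpha$ is small in terms of $\Omega$.
Then $\|u(t)\|_\infty\to\infty$ as $t\to\infty$ for a nonempty open set of data in $\mathcal X$.

{\rm(ii)} For every $\alpha>0$ there is a doubly connected domain with analytic boundary on which all solutions with data in $\mathcal X$ are bounded, for every $\tau\ge0$.
\end{theorem}

The last result gives the blow-up rate for $\tau=0$. Set
\[
\mu(q):=\inf\frac{\int_\Omega e^{4\pi G(x,q)}|\nabla\varphi|^2\,dx}{\int_\Omega e^{4\pi G(x,q)}\varphi^2\,dx},
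\]
where $\varphi\in C^1(\overline\Omega)\setminus\{0\}$ vanishes near $q$.

\begin{theorem}\label{rate}
Let $\tau=0$, and suppose that $u(t)\wto4\pi\delta_q$ as $t\to\infty$, with $\kappa(q)>0$.
Then $\mu(q)>0$ and
\[
\lim_{t\to\infty}\frac1t\log\min_{p\in\partial\Omega}\int_\Omega u|x-p|^2\,dx=-\mu(q),\qquad
\limsup_{t\to\infty}\frac1t\log\|u(t)\|_\infty=2\mu(q).
\]
For each $\mu'<\mu(q)$, we have $\|u(t)\|_\infty\ge e^{2\mu't}$ outside a set of times of finite measure.
\end{theorem}

We do not decide whether blow-up occurs at critical points with $\kappa=0$, or at critical points that are not extrema of the kinds above.
We also do not determine the rate for $\tau>0$.

The proofs develop two ideas of \cite{LL}.
The first is to compute the energy of concentrating steady states at a quantized mass, treating the boundary by reflection, and to confine the solution to a region without steady states.
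Here the computation is needed for almost steady states, and the region is a neighborhood of Dirac masses at a finite energy level.
The second idea is to control concentration without symmetry through a one-dimensional inequality for a mass function.
We use a Riccati inequality of this kind for almost steady states, and we adapt the isoperimetric comparison of \cite[Section~8]{LL} to get the upper bound in Theorem~\ref{rate}.

Sections~\ref{s:prelim} and~\ref{s:conc} contain the energy estimates and the analysis of concentrating sequences.
Global existence and Theorem~\ref{necessary} follow in Sections~\ref{s:global} and~\ref{s:nec}.
Sections~\ref{s:suff}, \ref{s:ex} and~\ref{s:rate} prove Theorems~\ref{sufficient}, \ref{examples} and~\ref{rate}.

\section{Energy estimates and boundary coordinates}\label{s:prelim}
We use the standard local theory \cite{NSY,SS,BBTW}.
Data in $\mathcal X$ generate a unique maximal solution in $C([0,T_{\max});\mathcal X)$, which depends continuously on the data and is smooth and positive for $t>0$.
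If $\|u(t)\|_2$ is bounded, then $T_{\max}=\infty$ and $u$ is bounded.
We also use that $G$ is smooth off the diagonal, with $0<G\le C(1+|\log|x-y||)$ and $|\nabla G|\le C|x-y|^{-1}$.

Call $(u,v)\in C^2(\overline\Omega)^2$ \emph{admissible} if $u>0$, $v\ge0$, $\partial_\nu v=0$ and $\int u=4\pi$. Define
\begin{gather*}
f:=\Delta v-\alpha v+u,\qquad w:=Gf=Gu-v,\qquad
\D(u,v):=\int u|\nabla(\log u-v)|^2+\|f\|_2^2,\\
E(u):=\int u\log u-\frac12\int u\,Gu,\qquad
\F(u,v):=\int(u\log u-uv)+\frac12\int(|\nabla v|^2+\alpha v^2).
\end{gather*}
Steady states are the admissible pairs with $\D=0$, and we call their first components \emph{steady densities}.
Since $\F-E=\frac12\int(|\nabla w|^2+\alpha w^2)$, we have
\begin{equation}\label{basic}
0\le\F-E\le C\D,\qquad-\Delta v\le u-f,\qquad\|v\|_2^2\le C(1+\D).
\end{equation}

\begin{lemma}
Along a solution, $\F$ decreases to a finite limit $\F_\infty$, and
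\begin{equation}\label{diss}
\D\le-(1+\tau)\F',\qquad\int_0^{T_{\max}}\D\,dt<\infty.
\end{equation}
For Lipschitz $\phi$ and $y:=\|u\|_2^2$, we have
\begin{gather}
\Bigl|\frac d{dt}\int u\phi\Bigr|\le\|\nabla\phi\|_\infty\sqrt{4\pi\D},\label{speed}\\
\frac d{dt}\int\phi^2\log u\ge-\int\Bigl|\nabla\phi-\frac12\phi\nabla v\Bigr|^2,\label{logu}\\
y'\le Cy(y+\D).\label{L2}
\end{gather}
\end{lemma}

\begin{proof}
We have $-\F'=\int u|\nabla(\log u-v)|^2+\tau\|\partial_tv\|_2^2$ and $f=\tau\partial_tv$.
The sharp Moser--Trudinger inequality \cite{CY,Cianchi} gives
\[
\log\int e^v\le\frac1{8\pi}\|\nabla v\|_2^2+\frac1{|\Omega|}\int v+C.
\]
By Jensen's inequality, $\int(u\log u-uv)\ge-4\pi\log\int e^v$.
Thus $\F$ is bounded below, and \eqref{diss} follows.
The Cauchy--Schwarz inequality gives \eqref{speed}.

For \eqref{logu} we test by $\phi^2/u$, in the spirit of \cite{DV}.
With $a:=\phi\nabla\log u$, the derivative equals $\int(a-\phi\nabla v)\cdot(a-2\nabla\phi)$, and we minimize over $a$.
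Finally,
\[
y'+2\|\nabla u\|_2^2\le\int u^2(u-f)\le C\|u\|_{H^1}\|u\|_2(\|u\|_2+\|f\|_2).
\]
Since $y\ge16\pi^2/|\Omega|$, Young's inequality gives \eqref{L2}.
\end{proof}

We next flatten the boundary near a point $q\in\partial\Omega$.
After an inversion if $q$ lies on an inner boundary curve, choose a smooth Jordan domain that contains $\Omega$, agrees with it near $q$, and has a boundary point outside $\overline\Omega$.
Map it conformally onto $\HH:=\{z_2>0\}$, sending that point to $\infty$.
This gives a smooth conformal coordinate $z$ on all of $\overline\Omega$, with compact image $\omega\subset\overline\HH$.

Put $\sigma:=\log|dx/dz|$.
We normalize $z(q)=0$ and $\sigma(0)=0$, and fix $r_0\in(0,1)$ with $\overline\HH\cap B_{4r_0}\subset\omega$.
Boundary points near $q$ are identified with real numbers $\zeta$, and there $\partial_2\sigma=-e^\sigma\kappa$.
We fix a radial cutoff $0\le\chi\le1$ that equals $1$ on $B_{r_0}$ and is supported in $B_{2r_0}$.
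Set
\[
G_0(z,z'):=-\frac1{2\pi}\bigl(\log|z-z'|+\log|z-\overline{z'}|\bigr),\qquad
k:=G-G_0+\frac{\sigma(z)+\sigma(z')}{2\pi}.
\]

\begin{lemma}\label{kernel}
The kernel $k$ is symmetric, and $|k|\le C(1+|\log|z-z'||)$ on $\omega^2$.
On $(\omega\cap B_{3r_0})\times\omega$, the functions $k$ and $\nabla_zk$ are bounded and $\frac12$-H\"older continuous, and
$|\nabla_{z'}\nabla_zk|\le C(1+|\log|z-z'||)$.
Moreover,
\begin{equation}\label{gradk}
k(\zeta,\zeta)=R(\zeta),\qquad4\pi\nabla_zk(0,0)=\bigl(2\pi R'(q),-2\kappa(q)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The function $h:=G-G_0$ satisfies $\Delta_zh=\alpha e^{2\sigma}G$ in $\HH\cap B_{4r_0}$, and $\partial_{z_2}h=0$ on the axis.
Both $h$ and $G$ are bounded in $L^4$ with respect to $z$, and their $z'$-gradients are $O(|z-z'|^{-1})$.
Reflect evenly, and write $h$ and $\nabla_{z'}h$ as Newton potentials plus harmonic functions.
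This bounds $h(\cdot,z')$ in $W^{2,4}(B_{3r_0})\subset C^{1,1/2}$.
It also bounds $\nabla_{z'}h$ and gives the logarithmic bound for $\nabla_{z'}\nabla_zh$, which implies H\"older continuity in $z'$.
Finally, $R(\zeta)=h(\zeta,\zeta)+\sigma(\zeta)/\pi$, and \eqref{gradk} follows from symmetry and the boundary condition.
\end{proof}

To a density $u$ of mass $4\pi$ we associate $n:=e^{2\sigma}u$, extended by zero to $\HH$, and its even extension $\hat n$ to $\R^2$.
We write $G_0n$ and $kn$ for the integral operators applied to $n$. Then
\begin{equation}\label{split}
E(u)=E_0(n)-\frac12\iint k\,nn,\qquad E_0(n):=\int n\log n-\frac12\int n\,G_0n,
\end{equation}
and $\log u-Gu$ differs from $\log n-G_0n-kn$ by a constant.
For a Lipschitz vector field $X$ on $\omega$ tangent to $\partial\omega$, define
\begin{equation}\label{virial}
\V_n(X):=-\int_\omega nX\cdot\nabla_z(\log u-Gu)=\int n\dv X+\int nX\cdot\nabla(G_0n+kn).
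\end{equation}
If $X$ is supported in $B_{3r_0}$, extend it by $X(\bar z)=\overline{X(z)}$.
Since $\int\hat n=8\pi$, symmetrization gives
\begin{equation}\label{sym}
\begin{aligned}
\V_n(X)&=\frac1{32\pi}\iint K_X\,\hat n\hat n+\int nX\cdot\nabla kn,\\
K_X(z,z')&:=\dv X(z)+\dv X(z')-4\frac{(X(z)-X(z'))\cdot(z-z')}{|z-z'|^2}.
\end{aligned}
\end{equation}

For $\lambda>0$ and $\zeta\in\R$, let
\[
\rho:=|z-\zeta|,\qquad U_{\lambda,\zeta}:=\frac{8\lambda^2}{(\lambda^2+\rho^2)^2},\qquad m(r):=\int_{\{\rho>r\}}n.
\]
For $U=U_{\lambda,\zeta}$, the function $\log U-G_0U$ is constant, and
\begin{equation}\label{moments}
\int_\HH U=4\pi,\qquad\int_\HH U(z-\zeta)=(0,4\pi\lambda),\qquad\int_\HH U\rho=2\pi^2\lambda.
\end{equation}
At mass $4\pi$, $E_0$ is invariant under horizontal translations and mass-preserving dilations.
Hence $c_0:=E_0(U)$ is a universal constant. Put
\[
e(p):=c_0-8\pi^2R(p)\qquad\text{for }p\in\partial\Omega.
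\]

\begin{lemma}\label{limitenergy}
Let $\lambda_j\to0$ and $\zeta_j\to\zeta\in[-r_0,r_0]$.
Suppose that $N_j:=\lambda_j^2n_j(\zeta_j+\lambda_j\,\cdot)\to U_{1,0}$ in $L^1\cap L^2(\HH)$, and that $m_j(r)\le C(\lambda_j/r)^{3/5}$ for all $r>0$.
Then $E(u_j)\to e(\zeta)$ and $\int u_j\log u_j=8\pi\log(1/\lambda_j)+O(1)$.
\end{lemma}

\begin{proof}
The moments $\int|z|^{1/2}N_j$ are bounded.
With the convergence in $L^1\cap L^2$, this lets us pass to the limit in both terms of $E_0(N_j)=E_0(n_j)$.
Let $O:=\omega\setminus B_{2r_0}$. We use the interpolation inequality
\begin{equation}\label{interp}
\|g\|_{p/(p-1)}\le\|g\|_1^{1-2/p}\|g\|_2^{2/p},\qquad p\ge2.
\end{equation}
With $p=6$ it gives $\iint_{O^2}|k|n_jn_j\le Cm_j(r_0/2)^{5/3}\lambda_j^{-1/3}\to0$.
Off $O^2$, the kernel $k$ is bounded and continuous.
Thus $\iint k\,n_jn_j\to16\pi^2R(\zeta)$, and \eqref{split} applies.
\end{proof}

Let $U^*_{\lambda,\zeta}$ be the multiple of $U_{\lambda,\zeta}1_\omega$ with mass $4\pi$; the factor is $1+O(\lambda^2)$.
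Let $u_{\lambda,\zeta}$ be the corresponding smooth positive density on $\overline\Omega$.
Lemma~\ref{limitenergy} shows that
\begin{equation}\label{test}
\F(u_{\lambda,\zeta},Gu_{\lambda,\zeta})\to e(\zeta)\quad\text{as }\lambda\to0,\text{ uniformly for }|\zeta|\le r_0.
\end{equation}

\section{Concentrating sequences with small dissipation}\label{s:conc}
In this section $(u_j,v_j)$ are admissible pairs and $\D_j:=\D(u_j,v_j)$.
We often omit the index $j$.

\begin{lemma}\label{compact}
{\rm(a)} If $\|u_j\|_2$ is bounded and $\D_j\to0$, then a subsequence of $u_j$ converges in $L^2$ to a steady density.

{\rm(b)} If $(1+\D_j)/\|u_j\|_2^2\to0$, then along a subsequence $u_j\wto4\pi\delta_q$ for some $q\in\partial\Omega$.
In the coordinate at $q$, there are $\zeta_j\to0$ and $\lambda_j$ comparable to $\|u_j\|_2^{-1}$ such that
\begin{equation}\label{profile}
\lambda_j^2n_j(\zeta_j+\lambda_j\,\cdot)\to U_{1,0}\quad\text{in }L^1\cap L^2(\HH).
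\end{equation}
\end{lemma}

\begin{proof}
Let $\psi:=\sqrt u$. Expanding the square in $\D$ and using \eqref{basic}, we find
\begin{equation}\label{fisher}
4\|\nabla\psi\|_2^2+\int u|\nabla v|^2\le2\D+3\|u\|_2^2,\qquad\|v\|_{H^2}^2\le C(\D+\|u\|_2^2).
\end{equation}
In case (a), a subsequence of $(\psi,v)$ converges weakly in $H^1\times H^2$.
The limit satisfies $2\nabla\psi=\psi\nabla v$ and $v=G\psi^2$.
So $\psi^2$ is a multiple of $e^v$, and it is a steady density by elliptic regularity.

In case (b), put $\ell:=\|u\|_2^{-1}$.
Cover $\Omega$ by sets $\Omega\cap B_\ell(x)$, $x\in\overline\Omega$, with bounded overlap.
The Gagliardo--Nirenberg inequality on these sets and \eqref{fisher} give
\[
\ell^{-2}=\int\psi^4\le C\ell^{-2}\sup_x\int_{\Omega\cap B_\ell(x)}u.
\]
So some $B_\ell(x_j)$ carries mass at least $c>0$.
Set $\tilde\psi(y):=\ell\psi(x_j+\ell y)$ and $g(y):=\ell(\nabla v)(x_j+\ell y)$.
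By \eqref{fisher}, the norms $\|\tilde\psi\|_{H^1}$, $\|\nabla g\|_2$ and $\|\tilde\psi g\|_2$ are bounded.
Since $\int_{B_1}\tilde\psi^2\ge c$, Poincar\'e's inequality bounds $g$ in $H^1_{\rm loc}$.
Moreover,
\[
\|2\nabla\tilde\psi-\tilde\psi g\|_2^2+\|\dv g+\tilde\psi^2\|_2^2\le C\ell^2(1+\D)\to0.
\]
A subsequential limit of $\tilde\psi^2$ therefore has the form $e^W$, where $-\Delta W=e^W$ and $\int e^W\le4\pi$.
It is defined either on $\R^2$, or on a half-plane with the Neumann condition.

By \cite{ChenLi}, every entire solution of finite mass has $e^W=8\lambda^2(\lambda^2+|y-a|^2)^{-2}$, whose mass is $8\pi$.
Hence the limit domain is a half-plane.
By reflection, $e^W$ is a bubble centered on its boundary, with mass exactly $4\pi$.
No mass is lost, so $\tilde\psi^2$ converges in $L^1$, and also in $L^2$ because it is bounded in $L^3$.
Passing to the coordinate $z$ gives \eqref{profile}.
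\end{proof}

The next inequality is where the value $4\pi$ enters decisively. Put
\[
S(r):=\int n\min\{\rho,r\}=\int_0^rm,\qquad X_r:=(z-\zeta)\Bigl(1-\frac{\rho^2}{r^2}\Bigr)_+.
\]

\begin{lemma}\label{riccati}
For $|\zeta|\le r_0$ and $0<r\le r_0$,
\[
\Bigl|\V_n(X_r)-2m(r)-\int nX_r\cdot\nabla kn\Bigr|\le\frac{S(r)^2}{2\pi r^2}.
\]
\end{lemma}

\begin{proof}
Let $s:=\min\{1,\rho/r\}$, and let primes denote values at $z'$.
Then $X_r=(z-\zeta)(1-s^2)$ and $\dv X_r=2-4s^2+2\cdot1_{\{\rho>r\}}$. Hence
\[
K_{X_r}=2\bigl(1_{\{\rho>r\}}+1_{\{\rho'>r\}}\bigr)+2(T-s^2-s'^2),\qquad
T:=\frac{(s^2-s'^2)(\rho^2-\rho'^2)}{|z-z'|^2}.
\]
We have $|\rho-\rho'|\le|z-z'|\le\rho+\rho'$ and $\frac{|\rho-\rho'|}{\rho+\rho'}\ge\frac{|s-s'|}{s+s'}$.
Therefore $(s-s')^2\le T\le(s+s')^2$, that is, $|T-s^2-s'^2|\le2ss'$.
Since $\int s\hat n=2S(r)/r$, the claim follows from \eqref{sym}.
\end{proof}

\begin{proposition}\label{asym}
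Suppose that $\D_j\le1$ and $u_j\wto4\pi\delta_q$ with $q\in\partial\Omega$.

{\rm(a)} Along a subsequence, $\F(u_j,v_j)\to e(q)$, and $\int_Bu_j\le C_B\|u_j\|_2^{-3/5}$ for each disk $B\Subset\Omega$.

{\rm(b)} If $\D_j\log\|u_j\|_2\to0$, then $R'(q)=0$ and $\kappa(q)\ge0$.

{\rm(c)} If $\D_j=0$ for all $j$, then $R'(q)=\kappa(q)=0$.
\end{proposition}

\begin{proof}
Since $\|u_j\|_2\to\infty$, we may assume \eqref{profile}. Put $L:=\log(1/\lambda)$.
Recall that $\log u-Gu=(\log u-v)-w$.
The embedding $H^1\subset L^p$ has norm at most $C\sqrt p$, so $\|\nabla w\|_L\le C\sqrt{L\D}$.
We apply \eqref{interp} with $p=L$ to $n|X|$, and use $\lambda^{-2/L}=e^2$.
For tangent fields with $|X|\le1$, this gives
\begin{equation}\label{Vbound}
|\V_n(X)|\le C\sqrt\D\Bigl(\int n|X|^2\Bigr)^{1/2}+C\sqrt{L\D}\Bigl(\lambda+\int n|X|\Bigr).
\end{equation}

\emph{Step 1. Proof of {\rm(a)}.}
By \eqref{profile}, $S(\lambda)/\lambda\to\int_0^14\pi(1+r^2)^{-1}dr=\pi^2$.
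Hence $9\lambda\le S(r)\le4\pi r$ for $r\ge\lambda$.
Also $\int n|X_r|\le S$ and $\int n|X_r|^2\le rS$.
Lemma~\ref{riccati} and \eqref{Vbound} yield the Riccati inequality
\[
S'=m\le\frac{S^2}{4\pi r^2}+C\sqrt{LrS}\qquad\text{for }\lambda\le r\le r_0.
\]
Dividing by $S^2$ and integrating from $\lambda$ to $\lambda^{2/5}$, we obtain
\[
\frac\lambda{S(\lambda^{2/5})}\ge\frac1{\pi^2}-\frac1{4\pi}-o(1)-C\sqrt L\,\lambda^{1/10}.
\]
Since $\pi<4$, the right-hand side has a positive limit. Thus
\begin{equation}\label{Sbound}
rm(r)\le S(r)\le C\lambda\qquad\text{for }r\le\lambda^{2/5}.
\end{equation}
As $m$ is nonincreasing and $\omega$ is bounded, $m(r)\le C(\lambda/r)^{3/5}$ for all $r$.
Now (a) follows from Lemma~\ref{limitenergy} and \eqref{basic}.

\emph{Step 2. Proof of {\rm(b)}.}
Here $L\D\to0$. Take $X=(\chi,0)$ in \eqref{sym}.
The kernel $K_X$ is bounded and vanishes on $B_{r_0}^2$, so $\V_n(X)\to8\pi^2R'(q)$ by \eqref{gradk}.
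Hence $R'(q)=0$ by \eqref{Vbound}.

Let $J(r):=\int n\min\{\rho,r\}^2=2\int_0^rsm(s)\,ds$.
For $\lambda\le r\le\lambda^{2/5}$, Lemma~\ref{riccati}, \eqref{Vbound} and \eqref{Sbound} give
$m(r)\le C(\lambda^2r^{-2}+\lambda+\sqrt{J(r)})$. Therefore
\[
J(r)\le C\bigl(\lambda^2L+\lambda r^2+r^2\sqrt{J(r)}\bigr).
\]
From now on let $r:=\lambda^{1/2}L^{1/4}$.
Then $J(r)\le C\lambda^2L$, so $\V_n(X_r)=o(\lambda)$ by \eqref{Vbound}.
Also $S(r)^2/r^2=o(\lambda)$, and $\nabla kn\to(0,-2\kappa(q))$ uniformly on the support of $X_r$.
Lemma~\ref{riccati} now reads
\begin{equation}\label{balance}
m(r)=\kappa(q)\int nz_2\Bigl(1-\frac{\rho^2}{r^2}\Bigr)_++o(\lambda).
\end{equation}
The integral is at least $c\lambda$ by \eqref{profile}. Since $m\ge0$, we get $\kappa(q)\ge0$.

\emph{Step 3. Proof of {\rm(c)}.}
Now $u=\gamma e^{Gu}$ for a constant $\gamma$.
By Lemma~\ref{limitenergy},
\[
4\pi\log\gamma=2E(u)-\int u\log u=-8\pi L+O(1),
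\]
so $\gamma\le C\lambda^2$.
At points with $\rho\ge r$, the mass in $B_{r/2}(\zeta)$ contributes at most $-4\log\rho+C$ to $Gu$.
By \eqref{interp} with $p=6$ and \eqref{Sbound}, the remaining mass contributes at most $Cm(r/2)^{2/3}\lambda^{-1/3}\le C$.
Thus $n\le C\lambda^2\rho^{-4}$ for $\rho\ge r$, and $m(r)\le C\lambda^2r^{-2}=o(\lambda)$.
Then \eqref{balance} forces $\kappa(q)=0$.
\end{proof}

\section{Global existence}\label{s:global}
We first show that an interior disk cannot lose its mass faster than exponentially.

\begin{lemma}\label{leak}
Let $B\Subset\Omega$ be a disk with $\int_Bu(t)\to0$ as $t\to T_{\max}$.
Then $\int_Bu(t)\ge ce^{-Ct}$ for $t$ near $T_{\max}$.
\end{lemma}

\begin{proof}
Take $\phi\in C_c^\infty(B)$ with $\int\phi^2=1$, and set $b:=\nabla(\log u-v)$ and $I:=\int\phi^4|\nabla u|^2/u$.
Integration by parts and \eqref{basic} give
\begin{align*}
I&=\int\phi^4\nabla u\cdot b-\int\phi^4u\Delta v-\int\nabla\phi^4\cdot(\nabla u-ub)\\
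&\le\frac I2+2\|\phi^2u\|_2^2+C(1+\D).
\end{align*}
The embedding $W^{1,1}\subset L^2$ gives $\|\phi^2u\|_2^2\le CI\int_Bu+C$.
Hence $\|\phi^2u\|_2^2\le C(1+\D)$ near $T_{\max}$, and
\[
\int\phi^2|\nabla v|^2\le\int\phi^2v(u-f)+\frac12\int v^2\Delta\phi^2\le C(1+\D).
\]
By Jensen's inequality, \eqref{logu} and \eqref{diss}, we get $\log\int\phi^2u\ge\int\phi^2\log u\ge-C(1+t)$.
\end{proof}

\begin{lemma}\label{dirac}
If $u$ is unbounded, then $u(t_j)\wto4\pi\delta_q$ for some $t_j\to T_{\max}$ and $q\in\partial\Omega$.
\end{lemma}

\begin{proof}
Otherwise Lemma~\ref{compact}(b) gives $y\le C(1+\D)$ near $T_{\max}$.
Then $(\log y)'\le C(1+\D)$ by \eqref{L2}.
If $T_{\max}<\infty$, this bounds $y$ by \eqref{diss}.
If $T_{\max}=\infty$, each late unit interval contains a time with $\D\le1$, hence with $y\le C$, and again $y$ is bounded.
In both cases $u$ is bounded, a contradiction.
\end{proof}

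\begin{proof}[Proof of Proposition~\ref{global}]
Suppose that $T_{\max}<\infty$.
By \eqref{diss} and \eqref{speed}, $u(t)$ has a weak limit as $t\to T_{\max}$.
By Lemma~\ref{dirac}, the limit is a Dirac mass on $\partial\Omega$.
This contradicts Lemma~\ref{leak}.
\end{proof}

\section{A necessary condition for blow-up}\label{s:nec}
Let $\Lambda$ be the set of weak limit points of $u(t)$ as $t\to\infty$.
It is compact and connected, being the limit set of a continuous curve in a compact metric space.

\begin{lemma}\label{limitset}
Each element of $\Lambda$ is a steady density, or has the form $4\pi\delta_q$ with $q\in\partial\Omega$ and $e(q)=\F_\infty$.
\end{lemma}

\begin{proof}
Given $t_j\to\infty$, use \eqref{diss} to choose $t_j'\in[t_j,t_j+1]$ with $\D(t_j')\to0$.
By \eqref{speed}, $u(t_j)-u(t_j')\wto0$.
Apply Lemma~\ref{compact} and Proposition~\ref{asym}(a) at the times $t_j'$.
\end{proof}

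\begin{proof}[Proof of Theorem~\ref{necessary}]
By Lemma~\ref{dirac}, the Dirac masses form a nonempty closed subset of $\Lambda$.

Suppose first that $\Lambda$ also contains a steady density.
By connectedness, some sequence of steady densities converges to a Dirac mass $4\pi\delta_q\in\Lambda$.
Proposition~\ref{asym}(c) gives $R'(q)=\kappa(q)=0$.

Otherwise $\Lambda$ consists of Dirac masses on $\partial\Omega$, and Lemma~\ref{leak} applies to any disk $B\Subset\Omega$.
By \eqref{diss} there are $t_j\to\infty$ with $t_j\D(t_j)\to0$.
Along a subsequence $u(t_j)\wto4\pi\delta_q$, and Proposition~\ref{asym}(a) gives
\[
ce^{-Ct_j}\le\int_Bu(t_j)\le C\|u(t_j)\|_2^{-3/5}.
\]
Thus $\D(t_j)\log\|u(t_j)\|_2\le Ct_j\D(t_j)\to0$.
Proposition~\ref{asym}(b) yields $R'(q)=0$ and $\kappa(q)\ge0$.

If $\kappa\ne0$ on $\mathcal C$, only the second case occurs.
Then $\Lambda$ corresponds to a connected subset of $\partial\Omega$ on which $R$ is constant, by Lemma~\ref{limitset}.
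If $\mathcal C$ is finite, this subset is a single point.
\end{proof}

\section{Unbounded solutions for positive curvature}\label{s:suff}
We need a stability estimate for the logarithmic Hardy--Littlewood--Sobolev inequality.
Its derivation by duality from the inequality of Gui and Moradifam follows the approach of Carlen \cite{Carlen}.

\begin{lemma}\label{stability}
For each bounded $n\ge0$ supported in $\omega$ with mass $4\pi$, there is a bubble $U=U_{\lambda,\zeta}$ such that
\[
H:=\int n\log\frac nU\le3\bigl(E_0(n)-c_0\bigr).
\]
The bubbles can be chosen so that $(\lambda_j,\zeta_j)\to(0,0)$ whenever $n_j\wto4\pi\delta_0$.
\end{lemma}

\begin{proof}
Extend $W:=G_0n$ evenly to $\R^2$.
Let $\Pi_{\lambda,a}(z)\in\mathbb S^2$ be the inverse stereographic image of $(z-a)/\lambda$.
The finite measure $e^Wdz$ has no atoms, so it has a unique conformal barycenter \cite{DE}.
This means that $\int\Pi_{\lambda,a}e^W=0$ for exactly one $(\lambda,a)\in(0,\infty)\times\R^2$.
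By uniqueness and evenness, $a=\zeta$ is real.

Put $\varphi:=W-G_0U$ and $I:=\int_{\R^2}|\nabla\varphi|^2=\int_{\R^2}\varphi(\hat n-U)$.
Then $\int\Pi_{\lambda,\zeta}e^\varphi U=0$.
Under this condition, the inequality of \cite{GM}, written on $\R^2$, states that
\[
8\pi\log\Bigl(\frac1{8\pi}\int_{\R^2}e^\varphi U\Bigr)\le\int_{\R^2}\varphi U+\frac I4.
\]
By Jensen's inequality, the left-hand side is at least $\int\varphi\hat n-2H$.
Hence $\frac34I\le2H$.
Since $\log U-G_0U$ is constant, $E_0(n)-c_0=H-\frac14I\ge\frac13H$.

Now let $n_j\wto4\pi\delta_0$.
Then $W_j\to-4\log|z|$ in $L^1_{\rm loc}$, so $\int e^{W_j}\to\infty$.
Fix $\delta>0$.
On $\{|z|>\delta\}$, the mass in $B_{\delta/2}$ contributes a factor at most $C|z|^{-3}$ to $e^{W_j}$.
By Jensen's inequality, the remaining mass contributes at most an average of the functions $|z-z'|^{-\eps_j}$, where $\eps_j\to0$.
So $\int_{\{|z|>\delta\}}e^{W_j}$ is bounded, and $e^{W_j}/\int e^{W_j}$ concentrates at $0$.
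If $(\lambda_j,\zeta_j)$ stayed away from $(0,0)$ along a subsequence, the unit vector fields $\Pi_{\lambda_j,\zeta_j}$ would be equicontinuous at $0$.
This contradicts the barycenter condition.
\end{proof}

The next lemma shows that positive curvature makes the energy increase away from the Dirac masses.

\begin{lemma}\label{well}
Let $0\le u_j\in C(\overline\Omega)$ have mass $4\pi$, and let $u_j\wto4\pi\delta_q$ with $\kappa(q)>0$.
With the notation of Lemma~\ref{stability}, for large $j$,
\[
E(u_j)\ge e(\zeta_j)+\kappa(q)\int n_j|z-\zeta_j|+\frac16H_j.
\]
\end{lemma}

\begin{proof}
Young's inequality $ab\le a\log a-a+e^b$ gives
\begin{equation}\label{young}
\int gn\le H+\int_\HH(e^g-1)U.
\end{equation}
Let $O:=\omega\setminus B_\delta$ with $\delta>0$ fixed.
Taking $g=|\log|z-\cdot||\,1_O$ and integrating in $z$, we obtain
\begin{equation}\label{outer}
\iint_{O^2}|\log|z-z'||\,nn\le(H+C\lambda^2)\int_On=o(H+\lambda^2).
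\end{equation}
Put $\mathbf a:=4\pi\nabla_zk(\zeta,\zeta)$.
Expand $k$ at $(\zeta,\zeta)$ by Lemma~\ref{kernel}, and use \eqref{outer} with $\delta=r_0$. This gives
\[
\frac12\iint k\,nn\le8\pi^2R(\zeta)+\int n\bigl(\mathbf a\cdot(z-\zeta)+C_1\rho^{3/2}\bigr)+o(H+\lambda^2).
\]
Now take $g:=8\bigl(\mathbf a\cdot(z-\zeta)+C_1\rho^{3/2}+\kappa(q)\rho\bigr)1_\omega$.
On $\omega$ we have $e^g-1\le g+C\rho^2$.
By \eqref{gradk} and \eqref{moments},
\[
\frac18\int(e^g-1)U\le(2\pi^2-8\pi)\kappa(q)\lambda+o(\lambda)\le-c\lambda.
\]
Combining this with \eqref{young}, \eqref{split} and Lemma~\ref{stability}, we find
\[
E(u)-e(\zeta)-\kappa(q)\int n\rho\ge\Bigl(\frac13-\frac18\Bigr)H+c\lambda-o(H+\lambda^2)\ge\frac H6.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sufficient}]
(i) Let $e_0$ be the value of $e$ on $K$, and put $d(u):=\min_{q\in K}\int u|x-q|$.
Argue by contradiction along sequences, using Proposition~\ref{asym}(c) and Lemma~\ref{well}.
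We obtain $\delta,c>0$ such that every density with $d(u)\le\delta$ is not steady and satisfies
\[
E(u)\ge e(p)+c\int u|x-p|\quad\text{for some }p\in N.
\]
Decrease $\delta$ so that $N$ contains all $p\in\partial\Omega$ with $4\pi\operatorname{dist}(p,K)\le\delta$.

If $d(u)=\delta$, then $\int u|x-p|\ge\delta/2$ or $4\pi\operatorname{dist}(p,K)\ge\delta/2$.
Since $e>e_0$ on $N\setminus K$, there is $\eta>0$ with $\F\ge E\ge e_0+\eta$ on $\{d=\delta\}$.
The set
\[
\{(u_0,v_0)\in\mathcal X:d(u_0)<\delta,\ \F(u_0,v_0)<e_0+\eta\}
\]
is therefore forward invariant.
It is open, and it is nonempty by \eqref{test}.
For data in this set, Lemma~\ref{limitset} shows that $\Lambda$ consists of Dirac masses at points of $N$.
This proves the first assertion.
If $K=N\cap\mathcal C=\{q\}$, Theorem~\ref{necessary} gives $4\pi\delta_q\in\Lambda$.
Then $\F_\infty=e_0$, and so $\Lambda=\{4\pi\delta_q\}$.

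(ii) Put $d(u):=\int u|x-q|$ and $\beta(u):=\int nz_1$.
Choose $\delta>0$ so that $e(p)<e(q)$ whenever $0<4\pi|p-q|\le\delta$, no density with $d\le\delta$ is steady, and
\begin{equation}\label{ridge}
d(u)\le\delta,\quad\beta(u)=0\quad\Longrightarrow\quad E(u)\ge e(q).
\end{equation}
The last property follows from Lemma~\ref{well}.
Indeed, $\beta(u)=0$ gives $4\pi|\zeta|\le\int n\rho$, while $e(\zeta)=e(q)+o(|\zeta|)$.

There is $\eps>0$ such that $\D\ge\eps$ for all admissible pairs with $\delta/2\le d\le\delta$ and $|\F-e(q)|\le\eps$.
Otherwise Lemma~\ref{compact} and Proposition~\ref{asym}(a) would produce a steady density with $d\le\delta$, or a point $p$ with $0<4\pi|p-q|\le\delta$ and $e(p)=e(q)$.
In this region, \eqref{diss} and \eqref{speed} give $|\frac d{dt}d(u)|\le-(1+\tau)\sqrt{4\pi/\eps}\,\F'$.
Hence, for small $\eta>0$, every solution with $d(u_0)<\delta/2$ and $\F(0)<e(q)+\eta$ satisfies
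\begin{equation}\label{stay}
d(u(t))<\delta\quad\text{as long as }\F(t)\ge e(q)-\eta.
\end{equation}

Fix a small $\zeta_0>0$ and then a small $\lambda$.
By \eqref{test}, the data $(u_{\lambda,\zeta},Gu_{\lambda,\zeta})$ with $|\zeta|\le\zeta_0$ satisfy $d<\delta/2$ and $\F<e(q)+\eta$.
At $\zeta=\pm\zeta_0$ they also satisfy $\F<e(q)$ and $\pm\beta>0$.
Let $I_\pm$ be the set of $\zeta\in[-\zeta_0,\zeta_0]$ for which there is $t\ge0$ with
\[
d(u)<\delta\text{ on }[0,t],\qquad\F(t)<e(q),\qquad\pm\beta(u(t))>0.
\]
Both sets are nonempty and relatively open.
They are disjoint by \eqref{ridge} and the monotonicity of $\F$.
So some $\zeta$ belongs to neither.

For this $\zeta$, \eqref{ridge} and \eqref{stay} show that $\F(t)\ge e(q)$ and $d(u(t))<\delta$ for all $t$.
By Lemma~\ref{limitset}, $\Lambda$ consists of measures $4\pi\delta_p$ with $4\pi|p-q|\le\delta$ and $e(p)\ge e(q)$.
Thus $\Lambda=\{4\pi\delta_q\}$.
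\end{proof}

\section{Domains with and without blow-up}\label{s:ex}
Let $G_*$ be the Neumann Green function of $-\Delta$ with zero mean, and let $R_*$ be its boundary Robin function.

\begin{lemma}\label{smallalpha}
We have $\|R'-R_*'\|_\infty\le C(\Omega)\alpha$.
Let $Z$ be the unit disk or a flat cylinder, let $\Psi:\overline Z\to\overline\Omega$ be a conformal diffeomorphism, and put $\sigma:=\log|\Psi'|$.
If
\[
-\Delta P=\frac{e^{2\sigma}}{|\Omega|}-\frac1{|Z|}\quad\text{in }Z,\qquad\partial_\nu P=0\quad\text{on }\partial Z,
\]
then $R_*\circ\Psi=\sigma/\pi-2P+\text{\rm const}$ on each boundary circle.
\end{lemma}

\begin{proof}
Put $\tilde G:=G-(\alpha|\Omega|)^{-1}$.
The resolvent identity gives $\tilde G=(I-\alpha G)G_*=G_*-\alpha G_*\tilde G$.
Since $\alpha G$ is a contraction on $L^4$, the functions $\tilde G(\cdot,y)$ are bounded in $L^4$, uniformly in $y$ and $\alpha$.
Also $\nabla_xG_*(x,\cdot)$ is bounded in $L^{4/3}$.
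So the symmetric kernel of $G_*\tilde G$ is uniformly Lipschitz, which proves the first claim.

Let $G_Z$ be the Neumann Green function of $-\Delta$ on $Z$ with zero mean.
Comparing the equations gives $G_*(\Psi z,\Psi z')=G_Z(z,z')-P(z)-P(z')+\text{const}$.
The second claim follows, because $G_Z$ is rotation-invariant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{examples}]
(i) We apply Theorem~\ref{sufficient}(i) to the set $K$ of maximum points of $R$, with $N=\partial\Omega$.
It suffices to check that $\kappa>0$ on $K$, which is clear in the first case.

If $\Omega$ is simply connected, let $Z$ be the unit disk and put $W:=\sigma/\pi-2P+|z|^2/(2\pi)$. Then
\[
\Delta W=\frac{2e^{2\sigma}}{|\Omega|}>0\quad\text{in }Z,\qquad
\partial_\nu W=\frac{1+\partial_\nu\sigma}\pi=\frac{e^\sigma\kappa}\pi\quad\text{on }\partial Z.
\]
By Hopf's lemma, $\kappa>0$ at every maximum point of $R_*$.
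By Lemma~\ref{smallalpha}, the same holds for $R$ when $\alpha$ is small.

(ii) Parametrize the curve $x_1^4+x_2^4=1$ by $\Psi(s)$, $s\in\R/2\pi\mathbb Z$, with $\Psi(0)=(1,0)$ and
\[
|\Psi'(s)|^2=c\,a(s),\qquad a(s):=1+\tfrac12\cos2s-\tfrac14\cos4s>0,
\]
where $c$ is determined by the length of the curve.
Since $a$ is even and $\pi$-periodic, the parameters $s_*\in\frac\pi2\mathbb Z$ correspond to the four points on the axes.
At these points the curvature of the curve vanishes to second order, while $a'(s_*)=0$ and $a''(s_*)>0$.

The map $\Psi$ is real analytic.
For small $\eps$ it extends to a conformal embedding of the closure of $Z:=\{s+iy:|y|<\eps\}/2\pi\mathbb Z$.
Let $\Omega:=\Psi(Z)$. Then
\[
\frac{e^{2\sigma}}{|\Omega|}-\frac1{|Z|}=\frac{a(s)-1}{4\pi\eps}+g,
\]
where $g$ and $\partial_sg$ are bounded independently of $\eps$.
The $l$th Fourier coefficient of $g$ in $s$ is $O(1/|l|)$ for $l\ne0$.
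By the maximum principle for $-\partial_y^2+l^2$ with Neumann conditions, it contributes $O(|l|^{-3})$ to that of $P$.
So $g$ contributes $O(1)$ to $\partial_sP$, and Lemma~\ref{smallalpha} gives
\[
\partial_s(R_*\circ\Psi)=\frac{\sin2s\,(2-\cos2s)}{16\pi\eps}+O(1)\qquad\text{on }y=\pm\eps.
\]
Thus every critical point of $R_*$ satisfies $s=s_*+O(\eps)$ for some $s_*\in\frac\pi2\mathbb Z$.

The quantity $e^{-\sigma}|\partial_y\sigma|$ at $(s,0)$ is the curvature of the central curve, so $\partial_y\sigma(s,0)=O(\eps^2)$ at such a point.
Since $\sigma$ is harmonic, the boundary curvature there satisfies
\begin{align*}
e^\sigma\kappa=\pm\partial_y\sigma(s,\pm\eps)&=\pm\partial_y\sigma(s,0)-\eps\,\partial_s^2\sigma(s,0)+O(\eps^2)\\
&=-\eps\frac{a''(s_*)}{2a(s_*)}+O(\eps^2)<0
\end{align*}
for small $\eps$. Fix such an $\eps$.
Then $|R_*'|$ has a positive minimum on the compact set $\{\kappa\ge0\}$.
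By Lemma~\ref{smallalpha}, $\kappa<0$ on $\mathcal C$ for small $\alpha$.
This property is invariant under $(\Omega,\alpha)\mapsto(\theta\Omega,\theta^{-2}\alpha)$, so any value of $\alpha$ can be reached.
Theorem~\ref{necessary} now shows that all solutions are bounded.
\end{proof}

\section{The blow-up rate in the parabolic--elliptic case}\label{s:rate}
Assume the hypotheses of Theorem~\ref{rate}, and write $\mu:=\mu(q)$.
Theorem~\ref{necessary} gives $R'(q)=0$, and Lemma~\ref{limitset} gives $E(u(t))\to e(q)$.
Let $\lambda,\zeta,H$ be associated with $n(t)$ by Lemma~\ref{stability}, and put $U^*:=U^*_{\lambda,\zeta}$.
Lemma~\ref{well} and the Csisz\'ar--Kullback inequality imply
\begin{equation}\label{close}
\lambda+|\zeta|+H+\|n-U^*\|_1\to0\qquad\text{as }t\to\infty.
\end{equation}
The weight $e^{4\pi G(\cdot,q)}$ is comparable to $|z|^{-4}$.
Radial integration by parts near $0$ and Poincar\'e's inequality give the Hardy inequality
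\begin{equation}\label{hardy}
\int_\omega|z|^{-6}\varphi^2\le C\int_\omega|z|^{-4}|\nabla\varphi|^2
\end{equation}
for $\varphi$ vanishing near $0$. In particular, $\mu>0$.

We first bound the growth from above.
As in \cite[Section~8]{LL}, we compare the concentration function
\[
\M(s,t):=\sup_{|A|=s}\int_Au(t)
\]
with an explicit barrier.

\begin{lemma}\label{upper}
For each $\eps>0$ there are $s_0,c,C>0$ such that, for all $t\ge1$,
\[
\M(s_0,t)\le4\pi-ce^{-(\mu+\eps)t},\qquad\|u(t)\|_\infty\le Ce^{2(\mu+\eps)t}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1. The mass left outside small sets.}
Choose $\phi=e^{2\pi G(\cdot,q)}\varphi$, vanishing near $q$, with
\[
\int\phi^2=1,\qquad\int|\nabla\phi-2\pi\phi\nabla G(\cdot,q)|^2<\mu+\frac\eps2.
\]
For $O$ as in \eqref{outer}, that estimate and \eqref{close} give $\|\nabla G(u1_O)\|_2^2\le\iint_{O^2}G\,nn\to0$.
Hence $\nabla v\to4\pi\nabla G(\cdot,q)$ in $L^2(\operatorname{supp}\phi)$.
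By \eqref{logu}, $\int\phi^2\log u\ge-(\mu+\eps/2)t-C$.
If $|A|=s_0$, then $\int_A\phi^2\log u\le C$ and $\int_{\Omega\setminus A}\phi^2\ge1-Cs_0$.
Jensen's inequality on $\Omega\setminus A$ gives the first estimate for small $s_0$.

We may assume that $c\le1$ and $s_0\|u(1)\|_\infty\le2\pi$.
The relative isoperimetric profile of $\Omega$ equals $\sqrt{2\pi s}\,(1+O(\sqrt s))$ as $s\to0$, by \cite{Fall}.
So we may also assume that sets of area $s\le s_0$ have squared relative perimeter at least
\[
\mathcal I(s):=\frac{2\pi s}{1+C_0\sqrt s}.
\]

\emph{Step 2. The barrier.}
Fix $T>1$, and put $\delta:=ce^{-(\mu+\eps)T}$, $b:=c_1\delta^2$ and $W(s):=4\pi s/(b+s)$.
Define a strictly concave function $\overline\M$ by
\[
\overline\M(0)=0,\qquad\overline\M{}'(s)=W'(s)\exp\Bigl(-2C_0\int_0^s\frac{\sqrt r}{b+r}\,dr\Bigr).
\]
Then $\overline\M\le W$ and $\mathcal I\overline\M{}''=-W\overline\M{}'$, so
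\begin{equation}\label{barrier}
\mathcal I\overline\M{}''+\overline\M\,\overline\M{}'\le0.
\end{equation}
Also $\overline\M{}'\ge(1-4C_0\sqrt s)W'$.
Hence $\overline\M(s_0)\ge4\pi-C\sqrt b\ge4\pi-\delta$, if $c_1$ is small independently of $T$.
By Step 1 and concavity, $\M\le\overline\M$ on the parabolic boundary of $[0,s_0]\times[1,T]$.

\emph{Step 3. Comparison.}
Let $\Theta>4\pi/b$ and $\eta>0$.
Suppose that $\M$ first touches $\overline\M+\eta e^{\Theta t}$ at $(s,t)$, and put $\vartheta:=\overline\M{}'(s)\le4\pi/b$.
Consider the convex function
\[
\Phi(\theta):=\int(u(t)-\theta)_+=\max_{s'}\bigl(\M(s',t)-\theta s'\bigr).
\]
Since $\M(\cdot,t)$ is concave and $\overline\M$ is strictly concave, the maximum is attained in $[0,s_0]$ for $\theta$ near $\vartheta$.
Thus the same transform of the barrier touches $\Phi$ from above at $\vartheta$.
Its first two derivatives there are $-s$ and $-1/\overline\M{}''(s)$.

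It follows that $A:=\{u(t)>\vartheta\}$ and $\{u(t)\ge\vartheta\}$ both have area $s$.
With $j_h(\theta):=h^{-2}(h-|\theta-\vartheta|)_+$, it also follows that, as $h\to0$,
\[
\int j_h(u)=\frac{\Phi(\vartheta+h)+\Phi(\vartheta-h)-2\Phi(\vartheta)}{h^2}\le-\frac1{\overline\M{}''(s)}+o(1).
\]
The coarea formula gives $\int j_h(u)|\nabla u|\ge\sqrt{\mathcal I(s)}-o(1)$.
By the Neumann condition and the Cauchy--Schwarz inequality,
\[
\int_A\Delta u=-\lim_{h\to0}\int j_h(u)|\nabla u|^2\le\mathcal I(s)\overline\M{}''(s).
\]
Since $\int\dv((u-\vartheta)_+\nabla v)=0$, we have
$-\int_A\dv(u\nabla v)=-\vartheta\int_A\Delta v\le\vartheta\M(s,t)$.

Now $\int_Au(t')\le\M(s,t')$ for $t'\le t$, with equality at $t'=t$.
Together with \eqref{barrier}, this gives
\[
\Theta\eta e^{\Theta t}\le\int_A\partial_tu\le\vartheta\eta e^{\Theta t},
\]
a contradiction.
Letting $\eta\to0$, we obtain $\M\le\overline\M$.
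Therefore $\|u(T)\|_\infty\le\overline\M{}'(0)=4\pi/b$.
\end{proof}

For the opposite bounds we use a modified second moment.
For $\xi\in\partial\Omega$, let
\[
\A_\xi:=\Delta_x+4\pi\nabla_xG(\cdot,\xi)\cdot\nabla_x.
\]

\begin{lemma}\label{weight}
Let $0<\mu'<\mu$.
There are $\xi_0,A_0>0$ and $\phi\in C^{2,1}(\omega)$ such that $\phi>0$ off $0$, $\partial_\nu\phi=0$, and $\phi=\frac12|z|^2+A_0|z|^3$ near $0$.
For $|\xi|\le\xi_0$, the functions $\phi_\xi(z):=e^{2\sigma(\xi)}\phi(z-\xi\chi(z))$ satisfy $\partial_\nu\phi_\xi=0$ and
\begin{equation}\label{super}
2+(\A_\xi+\mu')\phi_\xi\le-|z-\xi|.
\end{equation}
\end{lemma}

\begin{proof}
Near $q$, Lemma~\ref{kernel} gives
\begin{equation}\label{powers}
\A_\xi|z-\xi|^l=e^{-2\sigma(\xi)}\bigl(l(l-4)+O(|z-\xi|)\bigr)|z-\xi|^{l-2}.
\end{equation}
Put $\varphi_0:=\chi|z|^3$.
By \eqref{powers}, there is a smooth $g\ge0$, vanishing near $0$, with $g\ge|z|+(\A_q+\mu')\varphi_0$.
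Since $\mu'<\mu$, the Lax--Milgram theorem solves
\[
(\A_q+\mu')\varphi_1=-g,\qquad\partial_\nu\varphi_1=0,
\]
in the completion of the test space defining $\mu$.
Testing by the negative part and using the strong maximum principle, we get $\varphi_1>0$ off $0$.

By \eqref{hardy} and elliptic estimates on dyadic half-annuli, $\varphi_1=o(|z|^2)$.
The functions $C|z|^{7/2}+\eta|z|^2$ are positive supersolutions near $0$.
Comparing and letting $\eta\to0$ gives $\varphi_1\le C|z|^{7/2}$, and then $|\nabla\varphi_1|\le C|z|^{5/2}$.
Set $\varphi:=\varphi_0+(1-\chi(z/\eps))\varphi_1$.
The cutoff produces an error $O(|z|^{3/2})$, supported where $|z|$ is comparable to $\eps$.
So $(\A_q+\mu')\varphi\le-|z|/2$ for small $\eps$.

Finally, let $\phi:=\frac12\chi|z|^2+A_0\varphi$.
By \eqref{powers}, $2+(\A_q+\mu')\phi\le-2|z|$ for large $A_0$.
On a fixed neighborhood of $0$, with $\varrho:=|z-\xi|$, the left-hand side of \eqref{super} is at most $C\varrho-3A_0\varrho+CA_0\varrho^2$, where $C$ is independent of $A_0$.
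For large $A_0$ this gives \eqref{super} near $0$.
Away from $0$, it follows by continuity in $\xi$.
The Neumann condition is preserved because $\partial_2\chi=0$ on the axis.
\end{proof}

\begin{lemma}\label{lower}
The function $Q(t):=\min_{|\xi|\le\xi_0}\int n\phi_\xi$ satisfies
\[
Q'\le-\mu'Q-c\|u\|_\infty^{-1/2}\quad\text{for almost all large }t.
\]
\end{lemma}

\begin{proof}
Put $Y_\xi:=e^{-2\sigma}\nabla_z\phi_\xi$, so that $\frac d{dt}\int n\phi_\xi=\V_n(Y_\xi)$.
Let $\rho=|z-\zeta|$ and $S:=\int n\rho$.
By \eqref{close}, $S\ge c\lambda$ and $\|u\|_\infty\ge c\lambda^{-2}$.

\emph{Step 1. The virial of the bubble.}
Let $U=U_{\lambda,\zeta}$.
Since $\log U-G_0U$ is constant, \eqref{virial} gives
\[
\V_{U^*}(X)=\int U^*X\cdot\nabla kU^*+\int U^*X\cdot\nabla G_0(U^*-U).
\]
On $\omega$ we have $|\nabla G_0(U^*-U)|\le C\lambda^2/(\lambda+\rho)$.
The field $\nabla kU^*$ is bounded, and it tends to $(0,-2\kappa(q))$ as $z\to0$ and $t\to\infty$.
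Also $Y_\zeta=z-\zeta+O(\rho^2)$.
By \eqref{moments},
\begin{equation}\label{Vbubble}
\V_{U^*}(Y_\zeta)=-8\pi\kappa(q)\lambda+o(\lambda),\qquad\V_{U^*}(X)=o(1)\|X\|_{W^{1,\infty}},
\end{equation}
uniformly over tangent fields $X$, since $X_2(0)=0$.

\emph{Step 2. The virial of the solution.}
Write $\V_n(X)=\iint\K_X\,nn$, where
\[
\K_X(z,z'):=\frac{\dv X(z)+\dv X(z')}{8\pi}+\frac12\bigl(X(z)\cdot\nabla_z+X(z')\cdot\nabla_{z'}\bigr)(G_0+k).
\]
For $z,z'\in B_{3r_0}$,
\begin{equation}\label{Klocal}
\K_X=\frac{K_X(z,z')+K_X(z,\overline{z'})}{16\pi}+\frac12\bigl(X(z)\cdot\nabla_zk+X(z')\cdot\nabla_{z'}k\bigr).
\end{equation}
Using such a formula near each boundary point, and its interior analogue, we get the bound $|\K_X|\le C\|X\|_{W^{1,\infty}}$ of Senba and Suzuki \cite{SS}.
By \eqref{close} and \eqref{Vbubble},
\begin{equation}\label{Vsmall}
\V_n(X)=o(1)\|X\|_{W^{1,\infty}}.
\end{equation}

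Now let $\K:=\K_{Y_\zeta}$. A direct computation gives $8\pi\K(z,\zeta)=2+\A_\zeta\phi_\zeta(z)$.
The field $z-\zeta$ has $K_{z-\zeta}=0$.
The difference $Y_\zeta-(z-\zeta)$ is bounded in $C^{1,1}$, and it vanishes at $\zeta$ together with its gradient.
Hence \eqref{Klocal}, Lemma~\ref{kernel} and the smoothness of $G$ off the diagonal give
\[
|\K(z,z')|\le C(\rho+\rho'),\qquad|\K(z,z')-\K(z,\zeta)|\le C\rho'\quad\text{if }\rho'\le\rho/2.
\]
Therefore $|\K(z,z')-\K(z,\zeta)-\K(\zeta,z')|\le C\min\{\rho,\rho'\}$, and
\[
\V_n(Y_\zeta)-\V_{U^*}(Y_\zeta)=\int(n-U^*)(2+\A_\zeta\phi_\zeta)+O\bigl(\|n-U^*\|_1(S+\lambda)\bigr).
\]

Put $\tilde n:=(n-U^*)_+$.
By \eqref{close} and scaling, $\int(U^*-n)_+\rho=o(\lambda)$ and $\int U^*\phi_\zeta=o(\lambda)$.
Thus $S\le\int\tilde n\rho+C\lambda$ and $Q\le\int\tilde n\phi_\zeta+o(\lambda)$.
From \eqref{super} and \eqref{Vbubble}, we conclude that
\begin{equation}\label{Vmain}
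\V_n(Y_\zeta)\le-8\pi\kappa(q)\lambda-\int\tilde n(\rho+\mu'\phi_\zeta)+o(S)\le-\mu'Q-cS.
\end{equation}

\emph{Step 3. The choice of center.}
The function $\phi_\xi$ is comparable to $|z-\xi|^2$, so $Q\le CS\to0$.
Hence a minimizer $\xi$ tends to $0$ and satisfies $\int n\,\partial_\xi\phi_\xi=0$.
Since $\partial_\xi\phi_\xi=-e^{2\sigma(\xi)}(z_1-\xi)+O(|z-\xi|^2)$, we get
\[
4\pi|\xi-\zeta|\le S+CQ\le CS.
\]
Thus $\|Y_\xi-Y_\zeta\|_{W^{1,\infty}}\le CS$.
The function $Q$ is locally Lipschitz, and for almost every $t$, \eqref{Vsmall} gives
\[
Q'=\V_n(Y_\xi)=\V_n(Y_\zeta)+o(S).
\]
The claim follows from \eqref{Vmain} and $S\ge c\|u\|_\infty^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rate}]
Lemma~\ref{upper} gives $\|u(t)\|_\infty\le Ce^{2(\mu+\eps)t}$.
Applied to disks of area $s_0$, it also gives $\int u|x-p|^2\ge ce^{-(\mu+\eps)t}$ for every $p$.
Integrating the inequality in Lemma~\ref{lower}, we find
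\[
\min_{p\in\partial\Omega}\int u|x-p|^2\le CQ\le Ce^{-\mu't},\qquad\int_1^\infty e^{\mu't}\|u(t)\|_\infty^{-1/2}\,dt<\infty.
\]
The last integrand exceeds $1$ wherever $\|u(t)\|_\infty<e^{2\mu't}$, so these times form a set of finite measure.
Letting $\eps\to0$ and $\mu'\to\mu$ gives the two limits.
\end{proof}

\end{document}
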